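\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\renewcommand{\AA}{\mathbb{A}}\newcommand{\KK}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fp}{\mathfrak{p}}
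\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ed}{Ed}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Decompositions of cuspidal supports]{Decompositions of cuspidal supports and the Steinberg homology of general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, in all degrees and in terms of cusp forms, the homology of congruence subgroups of $\GL_n$ over a number field with coefficients in the Steinberg module tensored with a complex algebraic representation. By Borel--Serre duality, this determines their Eisenstein cohomology. The answer is the cohomology of an explicit complex indexed by the decompositions of a cuspidal support. For $\GL_n(\ZZ)$, the only further input is whether certain central Rankin--Selberg values vanish.

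As applications, we obtain the Betti numbers of $\SL_n(\ZZ)$ and of the layers of Rognes's rank filtration of $K(\ZZ)$ for $n\leq 17$. We also show that the cohomology of $\SL_n(\ZZ)$ with constant coefficients detects the central vanishing of modular $L$-functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The reduced homology of the spherical building $\Delta$ of $\GL_n(k)$ is the Steinberg module $\St$. In \cite{PSW}, K.~Piterman, J.~Shareshian and V.~Welker study buildings through posets of decompositions. They resolve $\St$ by modules induced from Levi subgroups, and they show that the common basis complex of any spherical building has the homotopy type of a wedge of spheres.

Much of the interest in these complexes comes from arithmetic. Let $k$ be a number field and $\Gamma\leq\GL_n(k)$ a congruence subgroup. By Borel--Serre duality \cite{BS}, the groups $H_i(\Gamma;\St\otimes V)$ make up the cohomology of $\Gamma$. They also determine, rationally, the layers of J.~Rognes's rank filtration of algebraic $K$-theory \cite{Rognes,MPW}. Resolutions by integral decompositions have so far reached only small $i$. Their exactness is the subject of Rognes's connectivity conjecture, which fails for some Euclidean rings \cite{Counter} and is open for $\ZZ$. Our goal is to compute these groups for all $i$, with complex coefficients. For that, we decompose cuspidal supports in place of lattices.

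We first review what is known. G.~Harder treated $\GL_2$ \cite{Harder}, and $\SL_3(\ZZ)$ is treated in \cite{BHHM}. J.~Franke \cite{Fr98} constructed a spectral sequence for every reductive group. It degenerates when $V$ has regular highest weight (see also \cite{LS}), but in general it has non-zero differentials. In \cite{Fr08} he computed the summand of the trivial Hecke eigensystem by a complex of compact duals. The Betti numbers of $\SL_n(\ZZ)$ were found for $n\leq 7$ by computer \cite{EGS}, and for $n\leq 11$ no other summand occurs (see \cite{GG}). Recently, T.~Deng \cite{Deng} proved the Church--Farb--Putman conjecture, which says that $H_i(\SL_n(\ZZ);\St\otimes\QQ)=0$ for $i<n-1$.

We answer the following questions for every $n$.
\begin{enumerate}
\item What is the Steinberg homology of $\Gamma$, once the cusp forms on the groups $\GL_m$, $m\leq n$, are given?
\item What arithmetic information about these cusp forms is needed?
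\end{enumerate}

We describe the answer briefly; precise definitions are in Section \ref{sec:prelim}. Let $V$ be an irreducible algebraic representation, and let $\HH^i(V)$ be the limit over all levels of the duals of $H_i(\Gamma;\St\otimes V^\vee)$. A \emph{support} is a set $B$ of cuspidal representations $\pi=\pi^u|\det|^{c(\pi)}$ whose infinitesimal characters together form that of $V^\vee$. We call $c(\pi)$ the \emph{center} of $\pi$. Joining $\pi$ to $\pi|\det|$ by an edge makes $B$ a disjoint union of paths, called \emph{strings}. A set $F$ of edges decomposes $B$ into $r(F)$ subpaths, called \emph{blocks}. To $F$ we attach:
\begin{itemize}
\item the representation $J_F$ of $\GL_n(\AA_f)$ induced from the Speh representations of the blocks, listed by increasing center;
\item a finite-dimensional graded space $H_F$ of invariant differential forms, which is a tensor product of explicit exterior algebras, possibly multiplied by Euler classes.
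\end{itemize}
Cutting an edge $e\in F$ gives a restriction map $H_F\to H_{F\setminus e}$. It also gives a map $J_F\to J_{F\setminus e}$, namely an inclusion followed by the finite part of the intertwining operator that sorts the new blocks (see Equation \eqref{eq:me}). These maps define a complex
\[ C(B)=\bigoplus_{F} J_F\otimes H_F,\]
where a form of degree $a$ in $H_F$ has degree $a+r(F)-1$.

Our main results are as follows. The integer $q(B)$ is given by Equation \eqref{eq:q}.

\begin{theorem}\label{thm:main}
For every number field $k$ and all $n$, $V$ and $i$, there is an isomorphism of $\GL_n(\AA_f)$-modules
\[ \HH^i(V)\cong\bigoplus_{B} H^{\,i+n-1-q(B)}\big(C(B)\big),\]
where $B$ runs over the supports for $V$.
\end{theorem}

At level one the intertwining operators disappear. The \emph{range} of a block is the interval spanned by the centers of its members. Let $e\in F$ be an edge of the block $\beta$, joining $\pi$ to $\pi|\det|$. We say that cutting $e$ is \emph{obstructed} if $F$ has another block, with range contained in that of $\beta$, which has a member $\pi'$ such that
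\[ c(\pi')=c(\pi)+\tfrac12 \quad\text{and}\quad L\big(\tfrac12,\pi^u\times(\pi'^{\,u})^\vee\big)=0.\]

\begin{theorem}\label{thm:levelone}
Let $k=\QQ$. The dual of $H_i(\GL_n(\ZZ);\St\otimes V^\vee)$ is the direct sum, over the everywhere unramified supports $B$, of the cohomology in degree $i+n-1-q(B)$ of the complex $\bigoplus_F H_F$. The differential is the signed sum of the restriction maps along the cuts that are not obstructed.
\end{theorem}

If no cut is obstructed, this gives a product formula for the Poincar\'e polynomial (Corollary \ref{coro:poincare}). In particular, we get all Betti numbers of $\SL_n(\ZZ)$ for $n\leq 17$, and those of $\GL_n(\ZZ)$ with coefficients in the common basis complex (Corollary \ref{coro:rognes}). Obstructed cuts do change the answer:

\begin{corollary}\label{coro:central}
Let $f$ be a cuspidal eigenform of level one and weight $n\geq 16$. Let $B_f$ be the support formed by $f$ and $n-2$ unramified characters. Then $B_f$ contributes to $H^{\binom n2-2n+6}(\SL_n(\ZZ);\CC)$ if and only if the $L$-function of $f$ vanishes at its center.
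\end{corollary}

The complex of constant terms from which we start, and the answer for the trivial eigensystem, are due to Franke \cite{Fr08}. Grouping a support into strings and cutting between consecutive factors also appear in \cite{Deng}, where they give degree bounds. Restrictions of residual classes to the boundary were studied by J.~Rohlfs and B.~Speh \cite{RS}. The role of critical Rankin--Selberg values in rank-one Eisenstein cohomology is the subject of \cite{HR}. The new steps here are the following. We replace all automorphic forms with a given support by a strictly commutative cube of induced modules. We then show that the cohomology of this cube can be taken vertex by vertex, with the intertwining operators evaluated at a single point, so that no higher differentials occur.

Our methods say nothing about torsion, and they do not settle Rognes's conjecture for $\ZZ$. The cuspidal spectrum is an input to the formulas.

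\subsection*{Organization of the article}
Section \ref{sec:prelim} fixes notation and states the results we use. In Section \ref{sec:cube} we construct the cube. Section \ref{sec:arch} treats the archimedean places and proves Theorem \ref{thm:main}. In Section \ref{sec:Z} we specialize to $\GL_n(\ZZ)$.

\section{Preliminaries}\label{sec:prelim}

Let $k$ be a number field with adeles $\AA$, with $r_1$ real places and $r_2$ complex places. Let $G=\GL_n$ and $G_\infty=G(k\otimes\RR)$. We write $K$ for the standard maximal compact subgroup of $G_\infty$, and $\fg=\mathfrak k\oplus\fp$ for the complexified Lie algebra. Parabolic induction is normalized and is written $\sigma_1\times\cdots\times\sigma_r$. We fix an irreducible complex algebraic representation $V$ of $\mathrm{Res}_{k/\QQ}G$.

\subsection{The building and constant terms}
Set
\[ \HH^i(V)=\varinjlim_{K_f}\ \Ext^i_{G(k)}\big(\St,\,C(G(\AA_f)/K_f)\otimes V\big),\]
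where $C(-)$ denotes all complex functions. By Shapiro's lemma, $\HH^i(V)^{K_f}$ is the sum of the duals of $H_i(\Gamma;\St\otimes V^\vee)$, where $\Gamma=G(k)\cap gK_fg^{-1}$ and $g$ runs over $G(k)\backslash G(\AA_f)/K_f$. By \cite{BS}, this homology group is $H^{\mathrm{vcd}(\Gamma)-i}(\Gamma;V^\vee\otimes\mathrm{or})$, where $\mathrm{or}$ is the orientation character.

For a standard parabolic subgroup $P=MN$, let $\A_P$ be the space of automorphic forms on $N(\AA)M(k)\backslash G(\AA)$ with the generalized infinitesimal character of $V^\vee$. We allow $P=G$, and we fix no central character. Let $\X^r$ be the sum of the $\A_P$ for which $M$ has $r+1$ factors. The constant term that splits the $i$-th factor, taken with the sign $(-1)^i$, makes $\X$ a complex.

\begin{proposition}[{cf.\ \cite{Fr08}}]\label{prop:cech}
We have $\HH^i(V)\cong H^{i+n-1}(\fg,K;\X\otimes V)$.
\end{proposition}

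\begin{proof}
The augmented chain complex $\bigoplus_P\ZZ[G(k)/P(k)]$ of $\Delta$ has homology $\St$, in degree $n-1$ for our grading. Map it into the de Rham resolution of $C(G(\AA_f)/K_f)\otimes V$ on $G_\infty/K$. This shows that $\HH^i(V)$ is the cohomology in degree $i+n-1$ of the total complex of
\[ P\mapsto C^*\big(\fg,K;C^\infty(P(k)\backslash G(\AA))\otimes V\big).\]
Averaging over $N(k)\backslash N(\AA)$ is a quasi-isomorphism by van Est's theorem, and it turns pull-backs into constant terms. Finally, the inclusion of $\A_P$ is a quasi-isomorphism by Shapiro's lemma and Franke's theorem \cite[Theorem 18]{Fr98} for $M$.
\end{proof}

\subsection{Supports}\label{sub:supports}
For each embedding $k\to\CC$, the infinitesimal character of $V^\vee$ is a set of $n$ distinct elements of $\frac{n-1}2+\ZZ$, which we call \emph{entries}. A \emph{support} is a set $B$ of cuspidal automorphic representations of groups $\GL_m(\AA)$ whose infinitesimal characters partition the entries at each embedding. Its members are called \emph{factors}. They are pairwise distinct, and each is of the form $\pi=\pi^u|\det|^{c(\pi)}$ with $\pi^u$ unitary and $c(\pi)$ real.

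By Clozel's purity lemma \cite[Lemme 4.9]{Clozel}, each archimedean component $\pi_v$ is induced from representations $\delta(x,y)$ with $x+y=2c(\pi)$. If $v$ is complex, $\delta(x,y)$ is the character $z^x\bar z^y$. If $v$ is real, it is a discrete series of $\GL_2(\RR)$ with entries $x>y$, or a character with entry $x=y$; a character occurs once if the rank is odd and not at all if it is even. In particular, $c(\pi)\in\frac12\ZZ$.

Let $\Ed(B)$ be the set of edges $\{\pi,\pi|\det|\}$ in $B$. Strings, blocks and ranges are as in the introduction, and the center $c(\beta)$ of a block is the midpoint of its range. Fix a total order on the strings that refines the order of their centers. We order disjoint blocks by their centers, and break ties by the order of their strings. For $F\subseteq\Ed(B)$, we write $F^-$ and $F^+$ for the increasing and the decreasing sequence of its blocks.

A block $\beta=\{\pi_1<\cdots<\pi_d\}$ determines a Speh representation $\sigma_\beta$, and up to twist these form the discrete spectrum \cite{MW89}. The only non-zero cuspidal constant term of $\sigma_\beta$ is an embedding $\sigma_\beta\hookrightarrow\pi_1\times\cdots\times\pi_d$. We identify $\sigma_\beta$ with its image. If $\beta$ is cut into a lower block $\beta'$ and an upper block $\beta''$, then $\sigma_\beta\subseteq\sigma_{\beta'}\times\sigma_{\beta''}$.

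Let $\ell(B)$ be the number of pairs $x>y$, summed over all embeddings, such that $x$ is an entry of $\pi$, $y$ is an entry of $\pi'$ and $\pi<\pi'$. Writing $m(\pi)$ for the rank of $\pi$, we set
\begin{equation}\label{eq:q}
q(B)=\ell(B)+\sum_{\pi\in B}\Big(r_1\Big\lfloor \frac{m(\pi)^2}4\Big\rfloor+r_2\binom{m(\pi)}2\Big).
\end{equation}

\subsection{Eisenstein series}
Let $D=(\beta_1,\dots,\beta_r)$ be a sequence of blocks that partition $B$. Let $\OO_D$ be the ring of holomorphic germs at $0$ in the variables $\lambda_1,\dots,\lambda_r$. Let $S_D$ be the $\OO_D$-module of finite-order distributions supported at $0$. We identify $S_D$ with the polynomials on the Lie algebra $\fa_D$ of $\RR_{>0}^r$; the constant $1$ corresponds to evaluation at $0$. Define
\[ I(D)=S_D\otimes_{\OO_D}\big\{\text{holomorphic germs of sections of }\sigma_{\beta_1}|\det|^{\lambda_1}\times\cdots\times\sigma_{\beta_r}|\det|^{\lambda_r}\big\}.\]
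If $D$ lists the blocks of $F$, we also write $\OO_F$, $S_F$ and $\fa_F$.

An ordering $w$ of $B$ is a sequence of one-element blocks. Listing each block of $D$ increasingly gives an ordering $w(D)$, and $I(D)\subseteq I(w(D))$. We say that $w$ \emph{ascends} along the edge $\{\pi,\pi|\det|\}$ if it puts $\pi$ before $\pi|\det|$. Note that $w(F^+)$ ascends exactly along the edges in $F$.

The automorphic forms are the direct sum of the spaces $\A(B)$ of forms with cuspidal support $B$ \cite[III.3.2]{MW95}. Each ordering $w$ gives a cuspidal constant term $c_w:\A(B)\to I(w)$. We use the same notation for subsets of $B$. Then $\X=\bigoplus_B\X(B)$, where
\begin{equation}\label{eq:cells}
\X(B)=\bigoplus_{(B_1,\dots,B_r)}\A(B_1)\times\cdots\times\A(B_r)
\end{equation}
and the sum runs over the ordered partitions of $B$.

Let $E_D(f,\lambda)$ be the Eisenstein series attached to $D$. Its singularities lie on hyperplanes. Its constant term $c_w$ is $M(w(D)\to w;\lambda)f$ if $w$ keeps every block in increasing order, and is zero otherwise \cite[II.1.7]{MW95}. Here $M$ is the global intertwining operator. Let $\E(D)\subseteq\A(B)$ be the span of the Taylor coefficients at $0$ of the families $p(\lambda)E_D(f,\lambda)$, where $p$ is a polynomial that makes the family holomorphic. Non-zero polynomials act surjectively on $S_D$, so $c_{w(D)}$ maps $\E(D)$ onto $I(D)$.

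\begin{theorem}[{Franke \cite[Theorem 14]{Fr98}}]\label{thm:franke}
The subsets of $\Ed(B)$ can be listed as $F_1,\dots,F_N$ so that the spaces $\A_i=\E(F_1^+)+\cdots+\E(F_i^+)$ satisfy $\A_N=\A(B)$, and $c_{w(F_i^+)}$ induces an isomorphism $\A_i/\A_{i-1}\to I(F_i^+)$.
\end{theorem}

In \cite{Fr98}, the graded pieces are colimits over groupoids that permute blocks with equal centers. Our factors are distinct, so these groupoids have no non-trivial automorphisms, and each colimit is a single module $I(F^+)$.

\subsection{Invariant forms}\label{sub:forms}
Let $\pi$ be a factor. Let $\KK_\pi$ be the real algebra with one factor $\RR$ for each real character among the $\delta(x,y)$ in $\pi_\infty$, and one factor $\CC$ for each of the others. For a block $\beta$ of $d$ twists of $\pi$, set $L_\beta=\GL_d(\KK_\pi)$. If $m=m(\pi)$ is odd and $v$ is real, set
\begin{equation}\label{eq:sign}
\eta_v=\omega_{\pi_v}(-1)\,(-1)^{c(\pi)+(n-m)/2+p}.
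\end{equation}
Here $\omega_{\pi_v}$ is the central character, and $p$ is the number of factors of odd rank with smaller center. The sign $\eta_v$ is constant along a string. Let $\eta$ be the character of $L_\beta$ that is $\sgn\circ\det$ on the factors $\GL_d(\RR)$ with $\eta_v=-1$, and is trivial on the other factors.

\begin{definition}
We let $H(\beta)$ be the graded space of complex differential forms on the symmetric space of $L_\beta/\RR_{>0}$ that transform under $L_\beta$ by $\eta$. We set $H_F=\bigotimes_\beta H(\beta)$, where $\beta$ runs over the blocks of $F$.
\end{definition}

These spaces are classical. Write $x_i$ for the form $\tr(X^i)$ of degree $i$. A factor $\GL_d(\CC)$ contributes $\Lambda(x_1,x_3,\dots,x_{2d-1})$. A factor $\GL_d(\RR)$ with $\eta_v=1$ contributes the exterior algebra on the forms $x_{4j+1}$ with $4j+1\leq 2d-1$. If $\eta_v=-1$, it contributes this algebra times the Euler form $e_d$ of degree $d$ when $d$ is even, and zero when $d$ is odd. Dividing by $\RR_{>0}$ keeps only those combinations of the forms $x_1$ that vanish on $\RR_{>0}$.

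Under restriction to block-diagonal matrices, $x_i\mapsto x_i\otimes1+1\otimes x_i$ and $e_{d'+d''}\mapsto e_{d'}\otimes e_{d''}$, where forms that do not exist are read as zero. In particular, restriction produces no component along $\fa_{F\setminus e}$, and so it maps $H_F$ to $H_{F\setminus e}$.

\subsection{Relative Lie algebra cohomology}
We use two standard results. For the first, let $\sigma$ be a module for the Levi factor of $P=MN$. Suppose that it has a generalized infinitesimal character that distributes the entries among the factors of $M$. Shapiro's lemma and Kostant's theorem \cite[III.3]{BW} give a quasi-isomorphism, natural in $\sigma$,
\begin{equation}\label{eq:kostant}
C^*(\fg,K;\Ind_P^G\sigma\otimes V)\longrightarrow C^{*-\ell}(\fm,K\cap M;\sigma\otimes W).
\end{equation}
Here $\ell$ counts the pairs of entries $x>y$ with $x$ in an earlier factor than $y$. The module $W$ is an irreducible summand of $H^\ell(\fn;V)$, twisted by $\delta_P^{1/2}$. The map evaluates at the identity and projects $\Lambda^*\fn^*\otimes V$ onto that summand.

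For the second, let $\xi\in i\,\mathrm{Lie}(K\cap M)$. Let $L$ be its centralizer in $M$, and let $\fu\subseteq\fm$ be the sum of its positive eigenspaces. Let $\sigma=A_\fq(\lambda)$ be a Vogan--Zuckerman module for $\fq=\fl+\fu$. Assume that $\sigma$ is unitary up to a positive character and has the infinitesimal character of $W^\vee$. The least eigenvalue $b$ of $\xi$ on $W$ has a one-dimensional eigenspace. Let $w^*$ be a corresponding eigenfunctional, and let $\zeta$ span the top exterior power of $\fu\cap\fp$.

\begin{theorem}[{Vogan--Zuckerman \cite{VZ}; see also \cite[VI.5]{BW}}]\label{thm:VZ}
Set $a=\tr(\xi|\fu\cap\fp)-b$.
\begin{enumerate}
\item The module $\sigma$ has a $(K\cap M)$-type $\mu$, of multiplicity one, on which the largest eigenvalue of $\xi$ is $a$. This eigenspace is a line $\CC v$. On every other type, the largest eigenvalue exceeds $a$.
\item The complex $C^*(\fm,K\cap M;\sigma\otimes W)$ has zero differential, and its cochains take values in $\mu\otimes W$. The formula
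\[ (1\otimes w^*)\,\omega(\zeta\wedge y)=\overline\omega(y)\,v,\qquad y\in\Lambda^*(\fl\cap\fp),\]
identifies it with the forms $\overline\omega$ on $\fl\cap\fp$ that transform by a certain character of the component group of $L\cap K$.
\end{enumerate}
\end{theorem}

\section{The cube of decompositions}\label{sec:cube}

In this section we fix a support $B$ and replace $\X(B)$ by a much smaller complex. For $F\subseteq\Ed(B)$, set
\[ \A^F(B)=\{\varphi\in\A(B) : c_w\varphi=0\text{ unless $w$ ascends along every edge in }F\}.\]
Note that $\E(F^+)\subseteq\A^F(B)$, and that $c_{w(F^+)}$ vanishes on $\A^{F'}(B)$ unless $F'\subseteq F$.

\begin{lemma}\label{lm:edges}
The constant term $c_{w(F^+)}$ induces an isomorphism
\[ \A^F(B)\Big/\sum_{F'\supsetneq F}\A^{F'}(B)\longrightarrow I(F^+).\]
Hence the filtration of $\A(B)$ by the spaces $\sum_{|F|\geq j}\A^F(B)$ has associated graded $\bigoplus_F I(F^+)$.
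\end{lemma}

\begin{proof}
Let $0\neq\varphi\in\A^F(B)$, and let $i$ be minimal with $\varphi\in\A_i$. By Theorem \ref{thm:franke}, $c_{w(F_i^+)}\varphi\neq0$, so $F\subseteq F_i$. Subtracting an element of $\E(F_i^+)\subseteq\A^F(B)$ lowers $i$. By induction, $\A^F(B)=\sum_{F'\supseteq F}\E(F'^+)$, so the image of $c_{w(F^+)}$ is $I(F^+)$.

Suppose in addition that $c_{w(F^+)}\varphi=0$. Then $F_i\neq F$, and the subtracted element is also killed by $c_{w(F^+)}$. The same induction gives $\varphi\in\sum_{F'\supsetneq F}\A^{F'}(B)$. The last claim follows because $c_{w(F^+)}$ kills $\A^{F'}(B)$ for every other $F'$ of the same size.
\end{proof}

\begin{lemma}\label{lm:holomorphic}
Let $F=\Ed(B)$. Then $E_{F^+}(f,\lambda)$ is holomorphic at $0$. In particular, if $\beta>\gamma$ are disjoint blocks not joined by an edge, then the operator $M\big((\beta,\gamma)\to(\gamma,\beta)\big)$ is holomorphic at $0$.
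\end{lemma}

\begin{proof}
Let $p$ be a product of linear forms, of least degree, such that $pE_{F^+}(f,\lambda)$ is holomorphic at $0$. Suppose that a linear form $t$ divides $p$. The Taylor coefficients of the restriction of $pE_{F^+}$ to $t=0$ lie in $\A^F(B)$. Their images under $c_{w(F^+)}$ are Taylor coefficients of the restriction of $pf$, which is zero. They therefore vanish by Lemma \ref{lm:edges}, contrary to the minimality of $p$. For the second claim, apply the first to the support $\beta\cup\gamma$ and take a constant term.
\end{proof}

Let $D$ be a sequence of the blocks of $F$ such that $w(D)$ ascends along all edges of $B$. Then $D$ can be sorted by adjacent swaps of the kind in Lemma \ref{lm:holomorphic}. Thus we get a map
\[ \rho_D=\sgn(D\to F^-)\,M(D\to F^-):I(D)\longrightarrow I(F^-),\]
where $\sgn$ is the sign of the permutation of the blocks.

\begin{definition}\label{def:cube}
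The \emph{cube} of $B$ is $\C(B)=\bigoplus_F I(F^-)$, with $I(F^-)$ in degree $r(F)-1$. Suppose that $e\in F$ lies in the $i$-th block of $F^-$. Let $D_e$ be obtained from $F^-$ by replacing this block with its lower and upper parts, in that order. The differential is the sum of the maps
\[ I(F^-)\subseteq I(D_e)\xrightarrow{\ (-1)^i\rho_{D_e}\ } I((F\setminus e)^-).\]
\end{definition}

\begin{theorem}\label{thm:cube}
There are quasi-isomorphisms $\X(B)\hookleftarrow\K(B)\twoheadrightarrow\C(B)$ of complexes of $(\fg,K)\times G(\AA_f)$-modules.
\end{theorem}

\begin{proof}
We call the summands in Equation \eqref{eq:cells} \emph{cells}. On a cell, $c_w$ is defined for every ordering $w$ that refines its ordered partition. For $Y\subseteq\Ed(B)$, let $\X^Y\subseteq\X(B)$ consist of the elements for which, in every cell, $c_w$ vanishes unless $w$ ascends along $Y$. This is a subcomplex, because constant terms are transitive. Set $\K(B)=\X^{\Ed(B)}$.

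\medskip\noindent\textbf{Step 1.} The inclusion $\K(B)\hookrightarrow\X(B)$ is a quasi-isomorphism.

\smallskip
Filter $\X(B)$ by the subcomplexes $\sum_{|Y|\geq j}\X^Y$, and apply Lemma \ref{lm:edges} to the parts of each cell. The associated graded is a sum of complexes indexed by the sets $Y$. A cell contributes to the complex of $Y$ exactly when, among the edges that join different parts, its partition ascends along those in $Y$ and no others. Let $F$ be the set of edges of $Y$ that lie inside parts. The contribution is then $I(D)$, where $D$ lists the parts in order and, within each part, the blocks of $F$ decreasingly. The identification is given by $c_{w(D)}$. Note that $w(D)$ ascends exactly along $Y$.

The differential can only shrink $F$. If it preserves $F$, then it splits a part into two sets of blocks, and so it can only turn decreasing pairs of blocks of $D$ into increasing ones. Filter by $|F|$, and then by the number of decreasing pairs in $D$. In the resulting graded complex the differential preserves $D$, and its components are $\pm$ the identity of $I(D)$.

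Now fix $Y$ and $D$. The cells that give $D$ arise by choosing a set of descents of $D$, that is, of adjacent pairs $\beta>\gamma$, and putting each chosen pair in one part. Every such choice is allowed. Indeed, the resulting parts are decreasing, so they contain no edge of $Y\setminus F$. Hence the complex for $(Y,D)$ is $I(D)$ tensored with the augmented cochain complex of a simplex, whose vertices are the descents of $D$. It is acyclic unless $D=F^-$. Since $w(F^-)$ ascends along every edge, the complex of $Y$ is acyclic unless $Y=\Ed(B)$. This proves Step 1.

\medskip\noindent\textbf{Step 2.} There is a surjective quasi-isomorphism $\K(B)\to\C(B)$.

\smallskip
The cells of $\K(B)$ are those whose partition ascends along all edges between different parts. By Lemmas \ref{lm:edges} and \ref{lm:holomorphic}, such a cell is isomorphic to $I(D)$, with inverse given by Eisenstein series on the parts. Call a cell \emph{simple} if every part is a single block. Map a simple cell to $\C(B)$ by $\rho_D$, and map all other cells to zero.

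We check that this commutes with the differentials. The differential of a simple cell cuts one block into its lower and upper parts. Compatibility then follows from the functional equation of the operators $M$. The signs agree because moving a block past the one being cut changes the sign of the permutation before the cut, leaves it unchanged after the cut, and shifts the position $i$ by one.

A non-simple cell has a simple cell in its differential only if one part consists of two blocks $\beta>\gamma$ and all other parts are blocks. There are then two such simple cells, containing $(\beta,\gamma)$ and $(\gamma,\beta)$. The maps to them are the identity and $M\big((\beta,\gamma)\to(\gamma,\beta)\big)$, with the same sign. Their images in $\C(B)$ cancel.

Finally, filter both complexes by $|F|$. By Step 1, the graded piece of $\K(B)$ for $F$ is quasi-isomorphic to its subcomplex consisting of the simple cell $I(F^-)$. On this cell our map is the identity.
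\end{proof}

\section{The archimedean places}\label{sec:arch}

\subsection{Separating the strings}
We write $M=r\,N_\infty\otimes N_f$, where $N_\infty$ and $N_f$ are the intertwining operators with Langlands' normalization \cite[I.1]{MW89}, \cite{Arthur}. These satisfy the cocycle relation. For the swap $(\pi,\pi')\to(\pi',\pi)$, with $t=\lambda_\pi-\lambda_{\pi'}$, we have
\begin{equation}\label{eq:r}
r=\frac{L(t,\pi\times\pi'^\vee)}{\varepsilon(t,\pi\times\pi'^\vee)\,L(t+1,\pi\times\pi'^\vee)},
\end{equation}
in terms of complete $L$-functions.

\begin{lemma}\label{lm:nested}
Let $\pi$ and $\pi'$ lie in different strings whose ranges intersect. Then the operator $N_\infty$ that swaps $\pi$ and $\pi'$ is holomorphic and invertible at $0$. Moreover, the number of pairs of entries $x>y$, with $x$ in the first factor and $y$ in the second, is the same for both orders.
\end{lemma}

\begin{proof}
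Let $\delta(x,y)$ and $\delta(x',y')$ occur in $\pi_v$ and $\pi'_v$. As $\pi$ and $\pi'$ run through their strings, $x$ and $x'$ run through disjoint intervals of entries, and so do $y$ and $y'$. If $x>x'$ and $y>y'$, these inequalities therefore hold along the whole strings. Adding them shows that the ranges are disjoint. By symmetry we conclude that
\begin{equation}\label{eq:nested}
(x-x')(y-y')<0.
\end{equation}
This gives the count of entries.

It also shows that the local $L$-factors of the pair, in either order, are finite at $0$ and at $1$. Indeed, at $0$ they are products of Gamma functions at positive arguments. These arguments are among $x-y'$, $x'-y$, $\max(x-x',y-y')$ and $\max(x'-x,y'-y)$. So the local normalizing factors are units. It remains to prove that the unnormalized operators are holomorphic in both directions, because the two normalized operators are inverse to each other.

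For two characters, the unnormalized operator is holomorphic wherever the local $L$-factor is finite. This settles complex $v$. For real $v$, Equation \eqref{eq:nested} lets us assume that $x>x'\geq y'>y$. Embed $\delta(x',y')$ in a product of characters. It is enough to move $\delta(x,y)$ past one character $\chi=|\cdot|^z\sgn^b$ with $x>z>y$. We have
\[ \delta(x,y)\subseteq|\cdot|^x\sgn^{a}\times|\cdot|^y\sgn^{a'}\]
for both pairs $(a,a')$ with $a+a'\equiv x-y+1 \pmod 2$. Moving $\chi$ to the left involves two rank-one operators, with parameters $y-z<0$ and $x-z>0$. The second converges. The first has no pole if we choose $a'$ so that $y-z+a'+b$ is odd. To move $\chi$ to the right, choose $a$ in the same way.
\end{proof}

Let $F^0$ be the sequence that lists the strings in increasing order and, within each string, the blocks of $F$ in increasing order. Suppose that two blocks appear in different orders in $F^0$ and in $F^-$. Then the ranges of their strings intersect. The same holds for the blocks that are swapped by $\rho_{D_e}$. So Lemma \ref{lm:nested} applies to all these swaps.

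Write $I(F^-)=I(F^-)_\infty\otimes_{\OO_F}J_F(\lambda)$. The first factor is defined like $I(F^-)$ from the archimedean components. The second is the flat $\OO_F$-module of holomorphic germs of finite-adelic sections, and its fiber at $0$ is $J_F$. Define $m_e(\lambda)$ as the inclusion given by cutting $e$, followed by $rN_f(D_e\to(F\setminus e)^-)$. This family is holomorphic at $0$, because $M$ is holomorphic and $N_\infty$ is invertible. Its value
\begin{equation}\label{eq:me}
m_e(0):J_F\longrightarrow J_{F\setminus e}
\end{equation}
is the map used in the definition of $C(B)$. The signs in $C(B)$ are those of Definition \ref{def:cube}.

\subsection{A single string}
Let $s=\{\pi_1<\cdots<\pi_d\}$ be a string of factors of rank $m$. In this subsection $G=\GL_{md}$, and $W$ is the coefficient module that Equation \eqref{eq:kostant} attaches to $s$ when the strings are listed in increasing order. For $F\subseteq\Ed(s)$, set $A_F=I(F^-)_\infty$. Then $A_F\subseteq A_{F'}$ for $F'\subseteq F$. We give $H_F\otimes\Lambda^*\fa_F^*\otimes S_F$ the polynomial de Rham differential along $\fa_F$.

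\begin{proposition}\label{prop:string}
There are $\OO_F$-linear quasi-isomorphisms
\[ \Phi_F:C^{*+q(s)}(\fg,K;A_F\otimes W)\longrightarrow H_F\otimes\Lambda^*\fa_F^*\otimes S_F\]
under which the inclusion $A_F\subseteq A_{F'}$ corresponds to restriction of forms and to the inclusion $S_F\subseteq S_{F'}$.
\end{proposition}

\begin{proof}
The representation $\pi_{1,\infty}$ is a Vogan--Zuckerman module for an element $\xi_1$ with centralizer $\KK_{\pi_1}^\times$. Let $\xi=\mathrm{diag}(\xi_1,\dots,\xi_1)$, with centralizer $L=\GL_d(\KK_{\pi_1})$, and let $\fu\subseteq\fg$ be the sum of its positive eigenspaces. Let $P_F=M_FN_F$ be the parabolic subgroup of $F^-$. The centralizer of $\xi$ in $M_F$ is $L_F=\prod_\beta L_\beta$. The representation $\sigma_F=\bigotimes_\beta\sigma_{\beta,\infty}$ is a Vogan--Zuckerman module of $M_F$ for $\xi$ \cite{Speh,VZ}. Let $b$ be the least eigenvalue of $\xi$ on $W$, let $W_b$ be its eigenline, and let $w^*$ be an eigenfunctional for it.

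Let $\fn_F^+=\fn_F\cap\fu$. Since $\xi$ is fixed by the Cartan involution, projection to $\fp$ gives an isomorphism
\begin{equation}\label{eq:u}
(\fu\cap\fm_F\cap\fp)\oplus\fn_F^+\cong\fu\cap\fp.
\end{equation}
For $F=\emptyset$, this shows that $\dim(\fu\cap\fp)=q(s)$.

In degree $\dim\fn_F^+$, the least eigenvalue of $\xi$ on $\Lambda^*\fn_F^*\otimes W$ is $b-\tr(\xi|\fn_F^+)$. Its eigenspace is the line $\Lambda^{\mathrm{top}}(\fn_F^+)^*\otimes W_b$. This line is spanned by Kostant's cocycle for the following Borel subalgebra: the sum of the negative eigenspaces of $\xi$ and the upper triangular subalgebra of $\fl$. The summand $W_F$ that it generates gives each block the entries of its factors. So $W_F$ is the summand selected by Equation \eqref{eq:kostant} for $\sigma_F$. By Equation \eqref{eq:u}, the number $a$ of Theorem \ref{thm:VZ} for $(\sigma_F,W_F)$ equals $\tr(\xi|\fu\cap\fp)-b$. In particular, it does not depend on $F$.

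Let $\mu_F$ and $v_F$ be as in Theorem \ref{thm:VZ}(1). Evaluation at the identity gives a map $\ev:\sigma_F\to\sigma_\emptyset$, which is non-zero on $\mu_F$ by Frobenius reciprocity. All eigenvalues of $\xi$ on $\ev(\mu_F)$ are at most $a$. Hence $\ev(\mu_F)=\mu_\emptyset$, and $\ev(v_F)$ is a non-zero multiple of $v_\emptyset$.

Let $\zeta$ span the top exterior power of $\fu\cap\fp$. For a cochain $\omega$ with values in $A_F\otimes W$, define $\Phi_F(\omega)$ by
\begin{equation}\label{eq:Phi}
(\ev\otimes w^*)\,\omega(\zeta\wedge y)=v_\emptyset\otimes\Phi_F(\omega)(y),\qquad y\in\Lambda^*(\fl_F\cap\fp),
\end{equation}
where $\ev:A_F\to\sigma_\emptyset\otimes S_F$ is again evaluation at the identity. By the two preceding paragraphs, this is well defined. Up to a non-zero constant, it is the map \eqref{eq:kostant} followed by the isomorphism of Theorem \ref{thm:VZ}(2), tensored with $S_F$. So it is an $\OO_F$-linear quasi-isomorphism. Apart from the domain of $y$, Equation \eqref{eq:Phi} does not involve $F$. This gives the compatibility with inclusions.

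It remains to identify the character by which the forms transform. The group $L_\emptyset\cap K$ meets every component of $L_F\cap K$, so by Equation \eqref{eq:Phi} we may assume that $F=\emptyset$. Let $v$ be real and $m$ odd. The non-trivial component for $\pi_i$ is represented by $-1\in\GL_m(k_v)$. This element acts on $\pi_{i,v}$ by $\omega_{\pi_{i,v}}(-1)$. On the algebraic coefficient module it acts by $(-1)^{m(c(\pi_i)+(n-m)/2-p')}$, where $p'$ is the total rank of the factors listed before $\pi_i$. By Equation \eqref{eq:nested}, strings of odd rank have disjoint ranges, so $p'\equiv p\pmod 2$. This gives the sign in Equation \eqref{eq:sign}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:cech} and Theorem \ref{thm:cube}, we must compute $H^*(\fg,K;\C(B)\otimes V)$. By Lemma \ref{lm:nested}, $N_\infty$ identifies $I(F^-)_\infty$ with $I(F^0)_\infty$, which is induced from the modules $A_{F\cap\Ed(s)}$ of the strings. By the cocycle relation, the maps of the cube become $\pm(\text{inclusion})\otimes m_e(\lambda)$.

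Apply Equation \eqref{eq:kostant} to the parabolic subgroup of the strings, which is independent of $F$. Then apply Proposition \ref{prop:string} to each string. We get $\OO_F$-linear quasi-isomorphisms
\[ C^{*+q(B)}(\fg,K;I(F^0)_\infty\otimes V)\longrightarrow H_F\otimes\Lambda^*\fa_F^*\otimes S_F\longleftarrow H_F.\]
The shift is $q(B)$ by the last assertion of Lemma \ref{lm:nested}. The second map is the inclusion of $H_F\otimes1\otimes1$. It is a quasi-isomorphism by the Poincar\'e lemma, and $\OO_F$ acts on its source through evaluation at $0$.

Both maps commute strictly with cutting an edge. For the second map this is the last remark of Subsection \ref{sub:forms}. Now tensor over $\OO_F$ with the flat modules $J_F(\lambda)$. We get $G(\AA_f)$-equivariant quasi-isomorphisms at all vertices of the cube, compatible with its maps. The last cube has vertices $H_F\otimes J_F$ and maps $\pm(\text{restriction})\otimes m_e(0)$. Its total complex is $C(B)$. \qed

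\section{The groups $\GL_n(\ZZ)$ and $\SL_n(\ZZ)$}\label{sec:Z}

From now on $k=\QQ$ and $K_f=\GL_n(\widehat\ZZ)$.

\begin{proof}[Proof of Theorem \ref{thm:levelone}]
If some factor of $B$ is ramified, then $J_F^{K_f}=0$. Otherwise $J_F^{K_f}$ is spanned by the spherical vector. This vector is preserved by the inclusions and by $N_f$. So $m_e(0)$ is the value at $0$ of the product of the scalars \eqref{eq:r} over the swapped pairs.

Let $\beta$ and $\gamma$ be blocks in different strings whose ranges intersect, and take $\pi\in\beta$ and $\pi'\in\gamma$. Then $\pi^u\not\cong\pi'^{\,u}$, for otherwise the strings would share a factor. Hence $L(z,\pi^u\times(\pi'^{\,u})^\vee)$ is entire. It has no zeros with $\mathrm{Re}\,z\geq1$ or $\mathrm{Re}\,z\leq0$ \cite{Shahidi}. Thus the only half-integer at which it can vanish is $\frac12$. Let $\nu$ be the order of vanishing there.

Suppose that $\gamma$ has range $[p,q]$, and write $[z\in\beta]$ for $1$ if $\beta$ has a factor with center $z$, and for $0$ otherwise. The scalar for the swap $(\beta,\gamma)\to(\gamma,\beta)$ is a function of $\lambda_\beta-\lambda_\gamma$. Pairs with $c(\pi)-c(\pi')=\frac12$ contribute order $\nu$, and pairs with $c(\pi)-c(\pi')=-\frac12$ contribute order $-\nu$. The sum telescopes to
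\begin{equation}\label{eq:order}
\nu\big([q+\tfrac12\in\beta]-[p-\tfrac12\in\beta]\big).
\end{equation}
For the swaps in $\rho_{D_e}$ this order is non-negative, by Lemmas \ref{lm:holomorphic} and \ref{lm:nested}.

Now cut a block $\beta$ with range $[a,b]$ into $\beta'$ and $\beta''$, with ranges $[a,u]$ and $[u+1,b]$. A block $\gamma>\beta$ is swapped with $\beta''$ if $\beta''>\gamma$. By Equation \eqref{eq:order}, this swap occurs and has a zero exactly when $\nu>0$, $\gamma$ has a factor with center $u+\frac12$, and $q<b$. Since $c(\gamma)\geq c(\beta)$, the inequality $q<b$ is equivalent to $[p,q]\subseteq[a,b]$. The case $\gamma<\beta$ is symmetric. So $m_e(0)=0$ if and only if the cut is obstructed.

For an unobstructed cut, $m_e(0)$ is the product of the leading coefficients of the scalars \eqref{eq:r}. We compute these in the variable $\lambda_\pi-\lambda_{\pi'}$ with $\pi$ in the earlier string, so that the two orders of a pair have inverse leading coefficients. Rescale the spherical vector of $J_F$ by the product of the leading coefficients for the permutation $F^0\to F^-$. Then every non-zero $m_e(0)$ becomes $1$.
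\end{proof}

Next we compute the complex of one string. Let $h_d(u)$ be the Poincar\'e polynomial of $H(\beta)$ for a block of length $d$ with trivial $\eta$, and set $h_0=1$. For example,
\[ h_d=\prod_{1\leq j\leq (d-1)/2}(1+u^{4j+1})\ \text{ in rank }1,\qquad h_d=\prod_{j=2}^d(1+u^{2j-1})\ \text{ in rank }2.\]
Define
\[ P^+=\frac{1+tu}{1-u\sum_{d\geq1}t^d(h_d-h_{d-1})},\qquad
P^-=\frac{1+t^2u^3}{1-u\sum_{d\geq2\text{ even}}t^du^d(h_d-h_{d-2})}.\]
For a string $s$, let $p_s(u)$ be the coefficient of $t^{|s|}$ in $P^+$ if $\eta$ is trivial, and in $P^-$ otherwise.

\begin{corollary}\label{coro:poincare}
If no cut of $B$ is obstructed, then $B$ contributes $u^{q(B)}\prod_sp_s(u)$ to
\[ \sum_i\dim H_i(\GL_n(\ZZ);\St\otimes V^\vee)\,u^{n+i}.\]
Suppose that $n\leq17$ and that $V$ is trivial or the determinant. Then no cut is obstructed, and the supports correspond to the partitions of the $n$ entries into singletons and pairs with difference $11$ or $15$.
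\end{corollary}

\begin{proof}
The complex of $B$ is the tensor product of the complexes of its strings, up to a shift. For one string it is dual to the length-$|s|$ part of the bar complex of the graded-commutative algebra $R=\bigoplus_d R_d$. Here $R_0=\CC$, and $R_d$ is the dual of $H(\beta)$ for $|\beta|=d$. The exponent of $u$ is the number of blocks plus the degree of the form.

Let $\theta$ be dual to $1$ in length one if $\eta$ is trivial, and dual to $e_2$ in length two otherwise. By Subsection \ref{sub:forms}, $R$ is a free $\CC[\theta]$-module. A basis consists of $1$ and the non-empty monomials in the duals of the $x_i$, each placed in the least length in which it exists. Let $U$ be the span of these monomials. Then $U[\theta]$ is an ideal with quotient $\CC[\theta]$. Also $U\cdot U\subseteq\theta U[\theta]$, because the product of monomials of lengths $d$ and $d'$ already exists in length $\max(d,d')$.

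Hence the bar complex of $R$ over $\CC[\theta]$ has zero differential modulo $\theta$. This shows that $\Tor^R(\CC,\CC[\theta])$ is the tensor algebra on the suspension of $U$. Since $\theta$ is central and kills $\CC$, it acts by zero on this group. So $\Tor^R(\CC,\CC)$ consists of two copies of it, the second shifted by the suspension of $\theta$. The Poincar\'e series is therefore $P^\pm$.

By \cite[Theorem F]{CL}, if the entries of an unramified factor differ by at most $16$, then it is a character or a twist of the cusp form of weight $12$ or $16$. The centers of two factors of the same rank then differ by an integer. So only the central values of these two forms matter. They are non-zero because $\Delta$ and $\Delta E_4$ are positive on the imaginary axis, and the weights are divisible by $4$.
\end{proof}

\begin{example}
Adding the contributions of $V=1$ and $V=\det$ gives the series $\sum_j\dim H^j(\SL_n(\ZZ);\CC)\,u^{\binom{n+1}2-j}$. Let $Q_d(u)$ be the coefficient of $t^d$ in $P^++P^-$ in rank one. For $n\leq11$ the series is $Q_n$. For instance, $Q_6=u^{11}+u^{12}+u^{13}+2u^{16}+u^{21}$ gives classes in degrees $10,9,8,5,5,0$, in agreement with \cite{EGS}. For $n=12$ the series is $Q_{12}+u^{12}Q_{10}$.
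\end{example}

\begin{proof}[Proof of Corollary \ref{coro:central}]
The two extreme entries belong to $f$. The characters form a string of length $2d$, where $d=(n-2)/2\geq7$, and the center of $f$ is the midpoint of its middle edge. We have $q(B_f)=n-1$, and the string $\{f\}$ contributes a factor $u$. The degree in the statement corresponds to $u^{3n-6}=u^{n}\cdot u^{4d-2}$.

In rank one, every term $t^au^j$ of $P^\pm$ has $j\geq2a-1$. If the central value is non-zero, then Corollary \ref{coro:poincare} shows that $B_f$ contributes only to exponents at least $n+4d-1$.

If the central value vanishes, then cutting the middle edge is always obstructed. The terms in which this edge is already cut thus form a direct summand. It is the tensor product of the complexes of two strings of length $d$ and that of $\{f\}$. For one of the two choices of $V$, the character $\eta$ is trivial. Since $d-1\geq6$ is a sum of odd integers greater than $1$, the term $t^du^{2d-1}$ occurs in $P^+$. So the exponent $n+4d-2$ occurs.
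\end{proof}

To finish, we return to the common basis complex $\CB(\ZZ^n)$. Recall from \cite{Rognes} that the $n$-th layer $\mathcal F_n/\mathcal F_{n-1}$ of the rank filtration of $K(\ZZ)$ is the spectrum of homotopy orbits of $\GL_n(\ZZ)$ acting on the suspension of $\CB(\ZZ^n)$.

\begin{corollary}\label{coro:rognes}
Let $b_{n,j}=\dim H_{j-1}(\mathcal F_n/\mathcal F_{n-1};\QQ)$. Then
\[ \prod_{n,j\geq1}\big(1-(-u)^jt^n\big)^{-(-1)^jb_{n,j}}=1+\sum_{n\geq1,\ i\geq0}\dim H_i(\GL_n(\ZZ);\St\otimes\QQ)\,t^nu^{n+i}.\]
Thus Theorem \ref{thm:levelone} determines all $b_{n,j}$, and Corollary \ref{coro:poincare} gives them explicitly for $n\leq17$.
\end{corollary}

\begin{proof}
The homotopy orbits of the doubly suspended buildings form a graded commutative monoid. Its rational homology has the right-hand side as Poincar\'e series. This homology is a connected commutative Hopf algebra \cite{AMP,BCGP}, so it is a free graded-commutative algebra. By \cite{MPW}, the spaces of the spectrum $\mathcal F_n/\mathcal F_{n-1}$ are the rank $n$ parts of the iterated bar constructions of this monoid. Each bar construction has free homology on the suspended generators, and products disappear on stabilization. So $b_{n,j}$ is the number of free generators of rank $n$ and degree $j$.
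\end{proof}

\begin{remark}
The type A hypothesis enters through the fact that constant terms of Speh representations are again products of Speh representations. For other groups, a constant term of a discrete representation need not be discrete, and we do not know what should replace the cube.
\end{remark}

\end{document}
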